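\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\title{\bf Boundary Harnack inequality and the sharp range of uniqueness for singular solutions of quasilinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$, $N\ge2$, be a bounded Lipschitz domain with $0\in\partial\Omega$, let $1<p<\infty$, and let $d$ be a measurable function such that
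\begin{equation}\label{fuchs}
|d(x)|\le C_0|x|^{-p}\quad\text{a.e. in }\Omega
\end{equation}
for some $C_0\geq 0$. We denote by $\cS(d)$ the set of positive weak solutions of
\begin{equation}\label{main}
-\dive\big(|\nabla u|^{p-2}\nabla u\big)-d(x)u^{p-1}=0\quad\text{in }\Omega
\end{equation}
which are continuous in $\overline\Omega\setminus\{0\}$ and vanish on $\partial\Omega\setminus\{0\}$. The question studied here is whether two elements of $\cS(d)$ must be proportional. For $p=2$ they are, by a result of Pinchover \cite{Pi}. For general $p$ and $C^2$ domains, Bidaut-V\'eron, Borghol and V\'eron \cite{BBV} proved a boundary Harnack inequality and an a priori estimate. Assuming a comparison principle, they deduced that two elements of $\cS(d)$ are comparable. They obtained proportionality for singular solutions when $p\le2$ and $d\ge0$, and when $p>2$, one solution has no critical point and $\liminf_{x\to0}|x||\nabla u|/u>0$. Fraas and Pinchover \cite[Conjecture 1.1]{FP} conjectured that \eqref{fuchs} alone is enough. They proved uniqueness for weakly Fuchsian potentials, and showed that the conjecture would follow from a strong comparison principle; see \cite{GP,Ho} for extensions to isolated boundary points.

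For $d=0$ the question is the Martin boundary problem for $p$-harmonic functions. Lewis and Nystr\"om \cite{LN} solved it for convex domains, for $C^1$ domains, and at sufficiently flat points of Lipschitz domains. To our knowledge it has remained open for general Lipschitz domains when $N\ge3$ and $p\neq 2$. Very recently Hara \cite{Ha} proved the boundary Harnack inequality in all uniform domains, potentials included. This gives comparability but not proportionality. Indeed, \cite{Ha} also contains a weighted equation for which the inequality holds while a quotient of solutions has no boundary limit.

Our main result determines the exponents for which the conjecture is true at a boundary point: {\it Let $\Omega$ be any bounded Lipschitz domain with $0\in\partial\Omega$. The elements of $\cS(d)$ are proportional, for every $d$ satisfying \eqref{fuchs}, if and only if}
\begin{equation}\label{range}
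1<p\le\min\{N,4\}.
\end{equation}
In this range, therefore, the hypotheses of \cite{BBV} on the sign of $d$, on the critical points, on the comparison principle and on the smoothness of $\partial\Omega$ can all be dropped. Outside it the conjecture is false, even in a ball.

Both halves come in a more precise form. On the positive side we prove: {\it Two elements $u,v$ of $\cS(d)$ are proportional under any one of the following assumptions:
\begin{itemize}
\item[\rm(H1)] $p\le\min\{N,4\}$;
\item[\rm(H2)] $p\le4$ and $\limsup_{x\to0}|x|^\eps u(x)=\infty$ for some $\eps>0$;
\item[\rm(H3)] $|x|^pd(x)\to0$ as $x\to0$, with no restriction on $p$.
\end{itemize}}
\noindent The last case includes $d=0$. Hence {\it the $p$-Martin boundary of every bounded Lipschitz domain, in the sense of \cite{LN}, is its topological boundary, for all $N\ge2$ and $1<p<\infty$.}

On the negative side we prove: {\it If $p>N$ or $p>4$, there exist $d$ satisfying \eqref{fuchs} and $u,v\in\cS(d)$ such that $v/u$ has no limit at $0$. If $p>N$ the two solutions can be taken bounded. If $p>4$ they can be taken comparable to $|x|^{-\beta}$ in an interior cone, for any $\beta>\max\{0,(N-p)/p\}$.} Thus $4$ is also the exact threshold for solutions with a power-like singularity. We leave one subcase undecided: unbounded solutions that grow more slowly than every power, when $N<p\le4$.

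As in \cite{BBV,FP}, a blow-up turns non-uniqueness into a pair of distinct ordered solutions which touch. The usual linearization says nothing at their common critical points. We use instead cut-off functions built from $\log u$, whose gradient degenerates together with the equation. For $2<p\le4$ they have to be corrected by a Hodge decomposition. The correction is controlled by the energy because $|\nabla u|^2\le C|\nabla u|^{p-2}$ locally, and this is where the exponent $4$ enters. For $p>4$, a function that is not constant along a curve of critical points, as in Whitney's example \cite{Wh}, produces walls which the linearized equation cannot cross.

Section 2 contains the boundary estimates and the uniqueness theorem. The counterexamples are constructed in Section 3.

\section{The boundary Harnack principle}

We write $\rho(x)=\dist(x,\partial\Omega)$. Near a boundary point $Q$, the domain is in suitable coordinates the epigraph of an $m$-Lipschitz function. We put $A_r(Q)=Q+re_N$ in these coordinates, and $A_r=A_r(0)$. Balls centred on $\partial\Omega$ are understood to be intersected with $\Omega$. Unless stated otherwise, constants depend on $N,p,C_0,\Omega$, and $f\asymp g$ means $cg\le f\le Cg$.

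\subsection{Estimates near the boundary in Lipschitz domains}

Let $u\in\cS(d)$ and $U=\log u$. Since $|d|\le C_0\rho^{-p}$, the Harnack inequality \cite{Tr} and the interior $C^{1,\alpha}$ estimate \cite{To} give
\begin{equation}\label{grad}
\rho(x)|\nabla U(x)|+\rho(x)^{1+\alpha}[\nabla U]_{C^\alpha(B_{\rho(x)/2}(x))}\le C .
\end{equation}
There is $c_0>0$ such that the following three estimates hold whenever $Q\in\partial\Omega\setminus\{0\}$ and $r\le c_0|Q|$. First, by the Harnack chain, H\"older and Carleson estimates \cite[Lemmas 2.2--2.5]{BBV},
\begin{equation}\label{carl}
c(\rho/r)^K\le u/u(A_r(Q))\le C(\rho/r)^\alpha\quad\text{in }B_{4r}(Q).
\end{equation}
Next, by the Caccioppoli and Hardy inequalities,
\begin{equation}\label{mass}
\int_{B_{2r}(Q)}u^p\rho^{-p}\le Cr^{N-p}u(A_r(Q))^p .
\end{equation}
Finally, since $|d|\le Cc_0^p\rho^{-p}$ in $B_{2r}(Q)$, Hardy's inequality gives
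\begin{equation}\label{coer}
\int\big(|\nabla f|^p-d|f|^p\big)\ge c\int|f|^p\rho^{-p}\qquad\forall f\in W^{1,p}_0(B_{2r}(Q)).
\end{equation}
By a covering argument, the integral of $u^p\rho^{-p}$ over $\Omega\cap\{r<|x|<2r\}$ is at most $Cr^{N-p}u(A_r)^p$ for small $r$. We refer to this as \eqref{mass} too.

Given $u\in\cS(d_1)$ and $v\in\cS(d_2)$, we shall always write
$$U=\log u,\quad V=\log v,\quad w=V-U,\quad G=|\nabla U|+|\nabla V|,\quad a=G^{p-2}.$$
The products $a|\nabla w|$ and $a|\nabla w|^2$ are taken to be $0$ where $G=0$. The first lemma is a localized form of the Picone and D\'\i az--Saa inequalities \cite{AH,DiS}.

\begin{lemma}\label{picone}
If $k\in\R$ and $\xi\ge0$ is Lipschitz with compact support in $\overline\Omega\setminus\{0\}$, then
\begin{equation}\label{pic}
\int_{\{w>k\}}v^pa|\nabla w|^2\xi\le C\int_{\{w>k\}}v^p\Big(\min\{1,w-k\}\,a|\nabla w||\nabla\xi|+|d_1-d_2|\xi\Big).
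\end{equation}
If $d_1=d_2$ and $w\le k$ on $\Omega\cap\partial B_r$, then $w\le k$ in $\Omega\setminus B_r$.
\end{lemma}

\begin{proof}
Multiplying $u$ by $e^k$, we may assume $k=0$. Put $F(X)=|X|^{p-2}X$ and
$$B(X,Y)=|X|^p-|Y|^p-pF(Y)\cdot(X-Y)\asymp(|X|+|Y|)^{p-2}|X-Y|^2 .$$
Suppose first that $\xi$ vanishes near $\partial\Omega$. Test the equation of $v$ with $(v^p-u^p)_+v^{1-p}\xi$, test that of $u$ with $(v^p-u^p)_+u^{1-p}\xi$, and subtract. This gives
\begin{multline*}
\int_{\{v>u\}}\big(v^pB(\nabla V,\nabla U)+u^pB(\nabla U,\nabla V)\big)\xi\\
=\int(v^p-u^p)_+\big((d_2-d_1)\xi-(F(\nabla V)-F(\nabla U))\cdot\nabla\xi\big),
\end{multline*}
and \eqref{pic} follows. In general we multiply $\xi$ by $\min\{1,(\rho/\eps-1)_+\}$. The additional term is at most $C\int_{\{\rho<2\eps\}\cap\operatorname{supp}\xi}v^p\rho^{-p}$, which tends to $0$.

For the last assertion, use a level $k'>k$. In this approximation we may take $\xi=\one_{\{|x|>r\}}$, because $(w-k')_+$ vanishes near $\partial B_r\cap\{\rho\ge\eps\}$. Then the continuous function $(w-k')_+\one_{\{|x|>r\}}$ is constant in $\Omega$, hence zero.
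\end{proof}

The next lemma rests on a De Giorgi iteration for the quotient, which is also the method of \cite{Ha}. What we need beyond \cite{Ha} is case (b), in which $\delta$ does not depend on $\eps$.

\begin{lemma}\label{strip}
Let $Q\in\partial\Omega\setminus\{0\}$, $r\le c_0|Q|$ and $0<\eps\le1$. Assume either
\begin{itemize}
\item[\rm(a)] $\eps=1$, or
\item[\rm(b)] $d_1=d_2$, and $w\le2\eps$, $\rho|\nabla w|\le\Lambda\eps$, $\rho G\ge1/\Lambda$ on $B_{2r}(Q)\cap\{w>0\}$.
\end{itemize}
There is $\delta>0$, depending only on the data and on $\Lambda$, such that if $w\le0$ in $B_{2r}(Q)\cap\{\rho\ge\delta r\}$, then $w\le\eps$ in $B_r(Q)$.
\end{lemma}

\begin{proof}
We rescale and normalize so that $r=1$, $v(A_1(Q))=1$ and $|d_i|\le C$. Put $\theta=\rho|\nabla w|/\eps$ and $q=\max\{p,2\}$. In both cases we have, on $B_2(Q)\cap\{w>0\}$,
$$\theta\le C,\qquad a|\nabla w|^2\ge c\,\eps^2\rho^{-p}\theta^q,\qquad\min\{1,w\}\,a|\nabla w|\le C\eps^2\rho^{1-p}.$$
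For $j\ge0$ set
$$k_j=\eps(1-2^{-j}),\quad F_j=\{w>k_j\}\cap B_{1+2^{-j}}(Q),\quad E_j=\int_{F_j}v^p\rho^{-p},\quad\delta_j=\sup_{F_j}\rho\le\delta .$$
Let $\xi$ be a cut-off function between the balls of indices $j+1$ and $j$, with $|\nabla\xi|\le C2^j$. By \eqref{pic}, $\int_{F_j}v^p\rho^{-p}\theta^q\xi\le C2^j\delta_jE_j$. H\"older's inequality then gives
$$\int_{F_j}v^p\rho^{-p}\theta\xi\le C2^j\delta_j^{1/q}E_j .$$
The function $f=\xi\min\{1,2^{j+1}(w-k_j)_+/\eps\}$ equals $1$ on $F_{j+1}$, and $\rho|\nabla f|\le C2^j(\theta\xi+\delta_j)\one_{F_j}$. Testing the equation of $v$ with $vf^p$, we find
$$\int\big(|\nabla(vf)|^p-d_2(vf)^p\big)=\int v^pB(f\nabla V+\nabla f,f\nabla V)\le C2^{jp}\int v^p\rho^{1-p}|\nabla f| .$$
With \eqref{coer} this yields $E_{j+1}\le C^{j+1}\delta_j^{1/q}E_j$.

On the other hand, if $x\in F_{j+1}$, the bound on $\theta$ shows that $F_j$ contains the ball of centre $x$ and radius $c2^{-j}\rho(x)$. By \eqref{carl}, $E_j\ge c2^{-jN}\rho(x)^{K'}$ for some $K'>0$. Hence $\delta_{j+1}\le C^{j+1}E_j^{1/K'}$, and
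$$E_{j+2}\le C^{j+1}E_j^{1+1/(qK')}.$$
By \eqref{mass}, $E_1\le C\delta^{1/q}$. If $\delta$ is small, it follows that $E_j\to0$.
\end{proof}

Let $g$ be the $p$-capacitary potential in $\Omega$ of a fixed closed ball contained in $\Omega$. In a $C^2$ domain $g\asymp\rho$, so the following statement extends the main estimates of \cite{BBV} to Lipschitz domains. Its consequence for the quotient of two elements of $\cS(d)$ also follows from \cite[Theorem 7]{Ha}.

\begin{theorem}\label{bhi}
Fix $A\in\Omega$. There exist $C,\alpha'>0$ such that every $u\in\cS(d)$ satisfies
$$\frac{u(x)}{g(x)}\le C\frac{u(y)}{g(y)}\quad\text{if }|y|/2\le|x|\le2|y|,\qquad
C^{-1}|x|^{\alpha'}\le\frac{u(x)}{g(x)u(A)}\le C|x|^{-\alpha'} .$$
Moreover the quotient of two elements of $\cS(d)$ is bounded above and below in $\Omega$.
\end{theorem}

\begin{proof}
Lemma \ref{strip} is local, so it applies to $u$ and $g$, in either order, with $r=c|Q|$. By the Harnack inequality, $\log(u/g)$ has bounded oscillation on $B_{2r}(Q)\cap\{\rho\ge\delta r\}$. By case (a) it has bounded oscillation on $B_r(Q)$. Two points of comparable norm which satisfy $\rho\ge c|x|$ are joined by a Harnack chain of bounded length. This proves the first estimate, and the second follows by iteration. If $u,v\in\cS(d)$, the oscillation of $w$ on $\Omega\cap\partial B_r$ is therefore bounded independently of $r$. By Lemma \ref{picone}, so is its oscillation on $\Omega\setminus B_r$.
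\end{proof}

\subsection{Estimates away from the critical set}

We use the following result of Lewis and Nystr\"om \cite[Lemma 4.28]{LN}. {\it If $h$ is positive and $p$-harmonic in $B_r(Q)$ and vanishes continuously on the boundary of the Lipschitz domain there, then, for $r$ below the Lipschitz scale of the domain,}
\begin{equation}\label{LN}
\rho|\nabla h|\ge ch\quad\text{in }B_{cr}(Q),\qquad c=c(N,p,m)>0 .
\end{equation}

\begin{lemma}\label{nondeg}
There is $\delta_0>0$ such that every $u\in\cS(d)$ satisfies $\rho|\nabla U|\ge c$ where $\rho(x)\le\delta_0|x|$.
\end{lemma}

\begin{proof}
Otherwise there are $d_n$, $u_n\in\cS(d_n)$ and $x_n$ with $\rho(x_n)/|x_n|\to0$ and $\rho(x_n)|\nabla U_n(x_n)|\to0$. Dilate by $1/\rho(x_n)$ about $x_n$, and normalize $u_n(x_n)=1$. The potentials tend to $0$ locally uniformly. By \eqref{grad} and \eqref{carl}, a subsequence converges in $C^1_{loc}$ to a positive $p$-harmonic function in an $m$-Lipschitz epigraph. The limit vanishes continuously on the boundary and has a critical point. This contradicts \eqref{LN} applied in a large ball.
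\end{proof}

\begin{lemma}\label{hopf}
Let $u,v\in\cS(d)$, and assume that $z=k-w\ge0$ in $\Omega$ for some constant $k$.
\begin{itemize}
\item[\rm(i)] $G=0$ on $\Omega\cap\partial\{z>0\}$.
\item[\rm(ii)] There is $c_1>0$ such that, if $Q\in\partial\Omega\setminus\{0\}$ and $r=c_1|Q|$, then $z\ge c\min\{1,z(A_r(Q))\}$ in $B_r(Q)$. If $z(A_r(Q))=0$, then $z\equiv0$ in $B_r(Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{logz}
\rho(x)G(x)\ge\gamma>0\quad\Longrightarrow\quad\rho(x)|\nabla z(x)|\le C_\gamma z(x).
\end{equation}
Rescale so that $\rho(x)=1$. By \eqref{grad} we may assume that $z(x)$ is small. Since $z\ge0$ is bounded in $C^{1,\alpha}$, its gradient at $x$ is then small too. Hence, on a ball of fixed radius about $x$, both $\nabla U$ and $\nabla V$ take their values in a ball which stays away from the origin. The functions $U$ and $V$ solve the same equation $\dive F(\nabla U)+(p-1)|\nabla U|^p=-d$. So $z$ solves there a uniformly elliptic equation $\dive(\mathbb A\nabla z)+\mathbf b\cdot\nabla z=0$, with $\mathbb A$ H\"older continuous and $\mathbf b$ bounded. The linear Harnack and Schauder estimates give \eqref{logz}.

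By \eqref{logz}, $z$ vanishes near each of its zeros at which $G>0$. This is (i).

For small $c_1$, the Harnack chains joining $B_{2r}(Q)$ to $A_r(Q)$ lie in $\{\rho\le\delta_0|x|\}$, where \eqref{logz} applies. This proves the last assertion of (ii). It also gives $z\ge2\eps$ on $B_{2r}(Q)\cap\{\rho\ge\delta r\}$, with $\eps=c_\delta\min\{1,z(A_r(Q))\}$. After $u$ is multiplied by a constant, $w$ becomes $2\eps-z$. By \eqref{logz} this function satisfies (b) of Lemma \ref{strip}, with $\Lambda$ independent of $\eps$ and $\delta$. Therefore $z\ge\eps$ in $B_r(Q)$.
\end{proof}

Estimates \eqref{grad}--\eqref{pic} and Lemmas \ref{strip}, \ref{nondeg} and \ref{hopf} hold, with the same proofs and at all scales, when $\Omega$ is a whole $m$-Lipschitz epigraph.

\subsection{The set of singular solutions}

In the four lemmas of this subsection we assume that $u,v\in\cS(d)$ are not proportional. By Theorem \ref{bhi}, $w$ is bounded. Put $z=\sup_\Omega w-w$. By Lemma \ref{picone}, as $r\to0$,
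\begin{equation}\label{limits}
\inf_{\Omega\cap\partial B_r}z\to0,\qquad\sup_{\Omega\cap\partial B_r}z\to\operatorname{osc}_\Omega w>0 .
\end{equation}
Consider the triples
$$\omega_n=\big(2^n\Omega,\;U(2^{-n}\cdot)-U(A_{2^{-n}}),\;z(2^{-n}\cdot)\big),$$
with the topology of local uniform convergence for the graphs and of $C^1_{loc}$ convergence for the functions. By \eqref{grad} this sequence is relatively compact. The set $X$ of its cluster points is a compact metrizable space. The dilation $\sigma$ which maps $\omega_n$ to $\omega_{n+1}$ induces a homeomorphism of $X$.

We denote an element of $X$ by $\omega=(D,U,z)$, and keep the notations $u=e^U$, $v=ue^{-z}$, $\rho$, $G$, $a$. Here $D$ is an $m$-Lipschitz epigraph, and $z$ is bounded and nonnegative. The functions $u$ and $v$ solve \eqref{main} in $D$ with the same potential, which is a weak$^*$ limit of rescalings of $d$ and satisfies \eqref{fuchs}. By \eqref{carl} they vanish continuously on $\partial D\setminus\{0\}$. Under (H3) they are $p$-harmonic.

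Put $S_t=\{0<z<t\}$. Since $\nabla z=0$ on $\{z=0\}$, inequality \eqref{pic} with $\xi=\zeta^2$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{cacc}
\int_{S_t}u^pa|\nabla z|^2\zeta^2\le Ct^2\int_{S_t\cap\{\nabla z\ne0\}}u^pa|\nabla\zeta|^2
\end{equation}
for every Lipschitz function $\zeta$ with compact support in $\overline D\setminus\{0\}$.

\begin{lemma}\label{touch}
For every $\omega\in X$, the function $z$ vanishes at some point of $D$ and is not identically zero.
\end{lemma}

\begin{proof}
Suppose that $z>0$ in $D$. The approximating functions are then bounded below by a positive constant on any given compact subset of $D$. By Lemma \ref{hopf}(ii), they are bounded below by a positive constant on the whole trace of the unit sphere. This contradicts \eqref{limits}. Exchanging $u$ and $v$, we see likewise that $z$ takes the value $\operatorname{osc}_\Omega w$.
\end{proof}

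\begin{lemma}\label{ergodic}
Under (H1), (H2) or (H3), there is an ergodic $\sigma$-invariant probability measure $\mu$ on $X$ whose support contains an element $\omega_*$ for which $r\mapsto U(A_r)$ is unbounded on $(0,\infty)$.
\end{lemma}

\begin{proof}
Suppose first that the original solution satisfies $\limsup_{r\to0}U(A_r)/\log(1/r)>0$. By \eqref{carl} this is the case under (H2). The function $f(\omega)=U(A_{1/2})$ is continuous, and its sums along the sequence $(\omega_n)$ telescope. Hence some weak limit of the empirical measures of this sequence is an invariant probability measure on $X$ with $\int f>0$. One of its ergodic components $\mu$ has the same property. By Birkhoff's theorem, $U(A_{2^{-n}})\to\infty$ for $\mu$-almost every $\omega$.

If the upper limit is not positive and $p<N$, then $r^{N-p}u(A_r)^p\to0$. Apply \eqref{pic} with $k<\inf w$ and with $\xi$ increasing from $0$ to $1$ on $r<|x|<2r$. By \eqref{mass} the right-hand side tends to $0$. So $w$ is constant, which is excluded.

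There remain the case $p=N$ and the case (H3). Since ergodic measures exist, it suffices to show that $U(A_r)$ is unbounded for every $\omega\in X$. Assume that it is bounded. If $p=N$, then $a\le C\rho^{2-p}$. In \eqref{cacc} take $t>\sup z$ and $\zeta=\min\{1,(2-|\log|x||/L)_+\}$. By \eqref{mass} the right-hand side is $O(1/L)$. Thus $z$ is constant, contrary to Lemma \ref{touch}. Under (H3), $u$ is $p$-harmonic, and it is bounded by \eqref{carl}. The upper bound in \eqref{carl} and the Harnack inequality for $\sup u-u$ give $u\le\theta\sup u$ on every sphere $\partial B_r$, with a fixed $\theta<1$. This is impossible.
\end{proof}

We now prepare the cut-off functions. For $\omega\in X$ let $\Gamma=\{x\in D:\rho(x)\ge\delta_0|x|\}$. There is $C_1$, independent of $\omega$, such that $|U(x)-U(A_r)|\le C_1$ whenever $x\in\Gamma$ and $r/2\le|x|\le2r$. Recall that $U(A_1)=0$. Replacing $\omega_*$ by one of its iterates, we may assume that $|U(A_R)|>2C_1+4$ for some $R>4$.

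Choose a smooth domain $O$, diffeomorphic to a ball and relatively compact in the domain of $\omega_*$. We take it to contain $\Gamma\cap\{1\le|x|\le R\}$, as well as a closed ball on which $z>t_*$ for some $t_*>0$. All these properties persist, with the same $R$, $O$, ball and $t_*$, in an open neighbourhood $\cU$ of $\omega_*$. We have $\mu(\cU)>0$. Let $\cR$ be an open annulus centred at $0$, with positive inner radius, which contains $\overline O$ and $\{1\le|x|\le R\}$. From now on constants may depend on these choices.

Take smooth radial functions $\xi_1,\xi_2\ge0$ with $\xi_1+\xi_2\le1$ such that
\begin{itemize}
\item $\xi_1=1$ for $|x|\le1$ and $\xi_1=0$ for $|x|\ge2$;
\item $\xi_1+\xi_2=1$ for $|x|\le R/2$ and $\xi_1+\xi_2=0$ for $|x|\ge R$.
\end{itemize}
Let $h(s)=\min\{1,(C_1+2-|s|)_+\}$. For $\omega\in\cU$ and a Lipschitz function $\phi$ with $|\phi|\le1$, define
$$\zeta_\phi=\xi_1+\xi_2\,h(U-\phi).$$
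This function is Lipschitz, because $U\to-\infty$ on $\partial D\setminus\{0\}$. It equals $1$ for $|x|\le1$ and $0$ for $|x|\ge R$. On $\Gamma\cap\{1\le|x|\le R\}$ it coincides with $h(U-\phi)$, since there $|U|\le C_1$ if $|x|\le2$, and $|U|\ge C_1+4$ if $|x|\ge R/2$.

For $\lambda>0$ and $t_0\le t_*$ set
$$\cU(\lambda,t_0)=\big\{\omega\in\cU:\ S_{t_0}\cap\cR\subset\Gamma\cap\{G\le\lambda\}\big\}.$$
These sets are relatively closed in $\cU$. For fixed $\lambda$, they increase to $\cU$ as $t_0\downarrow0$. Indeed, fix $\omega$, and let $x$ be a limit of points $x_n\in S_{t_n}\cap\cR$ with $t_n\to0$. By Lemma \ref{hopf}(ii), $x\notin\partial D$. By Lemma \ref{hopf}(i), $G(x)=0$. By Lemma \ref{nondeg}, $\rho(x)>\delta_0|x|$. So $x_n\in\Gamma$ and $G(x_n)\le\lambda$ for large $n$.

The next lemma is the main step.

\begin{lemma}\label{gate}
Let $p\le4$, let $\lambda$ be small, and let $\omega\in\cU(\lambda,t_0)$. For every $t\le t_0$ there is $\phi$ such that
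\begin{equation}\label{gateq}
\int_{S_{t/2}\cap\{\nabla z\neq0\}}a|\nabla\zeta_\phi|^2\le C\lambda^2t^{-2}\int_{O\cap S_t}a|\nabla z|^2 ,
\end{equation}
where $C$ does not depend on $\omega,\lambda,t_0,t$.
\end{lemma}

\begin{proof}
Put $\eta_t=\min\{1,2(1-z/t)_+\}$. It equals $1$ on $S_{t/2}$, and $|\nabla\eta_t|\le2t^{-1}|\nabla z|\one_{S_t}$. Recall that $G\le\lambda$ on $O\cap S_t$.

If $p\le2$, take $\phi=0$. The function $\eta_t$ vanishes on a fixed ball of $O$. By Poincar\'e's inequality, the left-hand side of \eqref{gateq} is at most
$$\lambda^p\int_O\eta_t^2\le C\lambda^p\int_O|\nabla\eta_t|^2\le C\lambda^2\int_Oa|\nabla\eta_t|^2 .$$

If $2<p\le4$, consider the vector field $W=\eta_t\one_{\{z>0\}}\nabla U$ on $O$. It satisfies $|W|\le\lambda$, and it is H\"older continuous by Lemma \ref{hopf}(i). We claim that
\begin{equation}\label{curl}
\curl W=\nabla\eta_t\wedge\nabla U\quad\text{in }\mathcal D'(O).
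\end{equation}
Indeed, $W$ is the $L^1$ limit of $(\eta_t-\eta_s)\nabla U$ as $s\to0$, so it suffices to show that $\nabla\eta_s\wedge\nabla U\to0$ in $L^1(O)$. Since $G^2\le Ca\le C$ on $O$, inequality \eqref{cacc} with a fixed cut-off function bounds this field in $L^2(O)$. It vanishes outside $S_s$, and $|O\cap S_s|\to0$. This proves \eqref{curl}.

Let $\nabla\phi$ be the orthogonal projection of $W$ onto the gradients in $L^2(O)$, with $\int_O\phi=0$. The standard estimates for the Neumann problem give $\phi\in C^1(O)$ and $\|\phi\|_\infty\le C\lambda\le1$. We cut $\phi$ off outside a neighbourhood of $\Gamma\cap\{1\le|x|\le R\}$ when forming $\zeta_\phi$. The field $W-\nabla\phi$ is divergence free and tangent to $\partial O$, and $O$ is simply connected. Hence the Friedrichs--Gaffney inequality \cite{Sc} gives
$$\|W-\nabla\phi\|_{L^2(O)}\le C\|\curl W\|_{L^2(O)} .$$
On $O\cap S_{t/2}$ we have $W=\nabla U$. So the left-hand side of \eqref{gateq} is at most
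$$\lambda^{p-2}\int_O|W-\nabla\phi|^2\le C\lambda^{p-2}\int_OG^2|\nabla\eta_t|^2\le C\lambda^{p-2}\lambda^{4-p}\int_Oa|\nabla\eta_t|^2 .$$
The last step uses $p\le4$.
\end{proof}

For $p$-harmonic functions the restriction on $p$ can be removed. We use a weighted estimate for second derivatives, of the type exploited by Damascelli and Sciunzi \cite{DS}.

\begin{lemma}\label{gate0}
Assume (H3) and let $\omega\in\cU$. If $t$ is small enough, then $\nabla\zeta_0=0$ a.e. on $S_{t/2}\cap\{\nabla z\ne0\}$.
\end{lemma}

\begin{proof}
Let $P=\{z>0\}$. We first find $\chi>1$ such that
\begin{equation}\label{sob}
\Big(\int_PG^p|\psi|^{2\chi}\Big)^{1/\chi}\le C\int_Pa|\nabla\psi|^2
\end{equation}
for all Lipschitz functions $\psi$ supported in a fixed compact subset of $D$. Put $f=|\nabla u|$ and $q=p-\frac12$. In $\{f>0\}$ the function $u$ is smooth, and each directional derivative of $u$ solves
$$\dive(f^{p-2}\mathbb A\nabla\,\cdot\,)=0,\qquad\mathbb A=I+(p-2)f^{-2}\nabla u\otimes\nabla u .$$
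Being the supremum of these derivatives, $f$ is a subsolution. Since $f=0$ on $D\cap\partial P$, we may test with $(f^{1/2}-\eps^{1/2})_+\psi^2\one_P$. This gives
$$\int_{P\cap\{f>\eps\}}f^{q-2}|\nabla f|^2\psi^2\le C\int_Pf^q|\nabla\psi|^2 .$$
Apply Sobolev's inequality to $(f^{q/2}-\eps^{q/2})_+\psi\one_P$ and let $\eps\to0$. For $\chi>1$ close to $1$ we obtain
$$\Big(\int_Pf^{q\chi}|\psi|^{2\chi}\Big)^{1/\chi}\le C\int_Pf^q|\nabla\psi|^2 .$$
We may assume $q\chi\le p$. Then $f^p\le Cf^{q\chi}$ and $f^q\le Ca$ on the compact set. Adding the same inequality for $v$, we get \eqref{sob}.

Take $t$ so small that $S_t\cap\cR\subset\Gamma$. Let $h_j$, $j\geq0$, be functions with values in $[0,1]$, supported in $\{C_1<|s|<C_1+3\}$ and equal to $1$ on $\{C_1+1\le|s|\le C_1+2\}$. We choose them so that $h_j=1$ on the support of $h_{j+1}$ and $|h_j'|\le C2^j$. Set
$$\zeta^j=\xi_2h_j(U),\qquad t_j=\tfrac t2(1+2^{-j}),\qquad Y_j=\int_{S_{t_j}\cap\{\zeta^j>0\}}G^p .$$
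The $\zeta^j$ are supported in a fixed compact subset of $D$. On $\Gamma\cap\{1\le|x|\le R\}$ they coincide with $h_j(U)$. Hence $|\nabla\zeta^j|\le C2^jG\one_{\{\zeta^j>0\}}$ a.e. on $S_t$. Apply \eqref{sob} to $\psi=(t_j-z)_+\zeta^j$ and use \eqref{cacc}. This gives
$$(2^{-j-2}t)^2\,Y_{j+1}^{1/\chi}\le C4^jt^2Y_j .$$
Moreover $Y_0\le C|O\cap S_t|$, which tends to $0$ with $t$. So $Y_j\to0$ if $t$ is small. Then $G=0$, and therefore $\nabla z=0$, a.e. on the part of $S_{t/2}$ where $\nabla\zeta_0\ne0$.
\end{proof}

\begin{theorem}\label{unique}
Let $u,v\in\cS(d)$. If (H1), (H2) or (H3) holds, then $v=ku$ for some constant $k>0$.
\end{theorem}

\begin{proof}
Suppose not, and take $\mu$ and $\cU$ as above. For each $\lambda=1/i$, $i\in\mathbb N$, choose $t_0=t_0(\lambda)$ such that $\mu(\cU(\lambda,t_0))\ge\mu(\cU)/2$. By Birkhoff's theorem, there is $\omega\in X$ whose forward and backward orbits visit each of these sets with frequency at least $\mu(\cU)/2$. We work with this $\omega$.

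\medskip\noindent{\it Step 1: a lower bound.} By Lemma \ref{touch}, there is a ball $B\Subset D$ in which $z$ vanishes somewhere but not identically. Since $z$ is Lipschitz on $B$, for small $t$ the function $\min\{z,t\}$ is at most $t/2$ on a subset of $B$ of measure $ct^N$. It equals $t$ on a fixed smaller ball. By Poincar\'e's inequality, $\int_{B\cap S_t}|\nabla z|\ge ct^{N+1}$. On $B$ we have $a|\nabla z|^2\ge c|\nabla z|^q$ with $q=\max\{p,2\}$. Therefore
\begin{equation}\label{lower}
\int_{B\cap S_t}u^pa|\nabla z|^2\ge ct^{q(N+1)} .
\end{equation}

\noindent{\it Step 2: the upper bound.} Fix $\lambda$. The visits to $\cU(\lambda,t_0)$ provide pairwise disjoint annuli $r_j\cR$, $j\in\mathbb Z\setminus\{0\}$, with $r_j$ increasing. In each of them the preceding lemmas apply after a dilation. We can arrange that $B$ lies between $r_{-1}\cR$ and $r_1\cR$, and that $|\log r_j|\le\Lambda|j|$ for large $|j|$. Here $\Lambda$ depends on $\mu(\cU)$ and $\cR$, but not on $\lambda$. Let $\zeta_{(j)}$ denote a cut-off function $\zeta_\phi$ transported to $r_j\cR$.

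Under (H3), take $\phi=0$ and use $\zeta=\zeta_{(1)}(1-\zeta_{(-1)})$ in \eqref{cacc}, at the level $t/2$. By Lemma \ref{gate0} the right-hand side vanishes for small $t$. This contradicts \eqref{lower}.

Now let $p\le4$. Put $D_0=B$. For $j\ge1$, let $D_j$ be the part of $D$ lying in $r_{-j}\cR$, in $r_j\cR$, or between them. Define
$$E_j(t)=t^{-2}\int_{D_j\cap S_t}u^pa|\nabla z|^2 .$$
Use \eqref{cacc} at the level $t/2$ with $\zeta=\zeta_{(j)}(1-\zeta_{(-j)})$, the two factors being given by Lemma \ref{gate}. On each of the sets $r_{\pm j}O$, the function $u$ is comparable to a constant. We obtain
$$E_{j-1}(t/2)\le C\lambda^2E_j(t)\qquad\forall j\ge1,\ t\le t_0 .$$
By \eqref{grad}, $|U(A_r)|\le C|\log r|$. With \eqref{mass} this gives $E_j(t_0)\le Ct_0^{-2}e^{C\Lambda j}$ for large $j$. Hence
$$E_0(2^{-j}t_0)\le Ct_0^{-2}\big(C\lambda^2e^{C\Lambda}\big)^j$$
for large $j$, with constants independent of $\lambda$. If $\lambda$ is small enough, this contradicts \eqref{lower} as $j\to\infty$.
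\end{proof}

\section{Existence of non-proportional singular solutions}

In this section $p>\min\{N,4\}$, so that $p>2$. We first construct $u$, and define $d$ by the equation. The gradient of $u$ will vanish on a family of walls which converge to the middle of a conical channel. We then show that these walls screen the middle of the channel from the rest of the domain.

\subsection{Two auxiliary constructions}

\begin{lemma}\label{back}
For every $\beta\ge0$ there is a positive function $u_0\le C|x|^{-\beta}$ which belongs to $\cS(d_0)$ for some $d_0$ satisfying \eqref{fuchs}, and which equals $|x|^{-\beta}$ in a truncated cone with vertex $0$ and axis $e_N$.
\end{lemma}

\begin{proof}
For small $\eps$ let $f=|x|^{-\beta}\min\{1,\rho/(\eps|x|)\}$. Let $h_n$ be the $p$-harmonic replacement of $f$ in $\{x\in\Omega:\rho<\eps|x|,\ |x|>1/n\}$, and let $H=\sup|x|^\beta h_n<\infty$. Take $x$ in this set and a nearest boundary point $Q$. The function $(h_n-2^\beta|x|^{-\beta})_+$ is a subsolution in $B_{c|x|}(Q)$ which vanishes on $\partial\Omega$. The boundary H\"older estimate \cite{HKM} gives
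$$|x|^\beta h_n(x)\le2^\beta(1+C\eps^\alpha H).$$
So $H\le2^{\beta+1}$ if $\eps$ is small. A subsequence converges to a function $h\le C|x|^{-\beta}$ which is $p$-harmonic in $\{\rho<\eps|x|\}$ and vanishes continuously on $\partial\Omega\setminus\{0\}$.

In the region $|x|\asymp r$, the function $\min\{h,cr^{-\beta}\}$ is a supersolution, and it equals $cr^{-\beta}$ on a ball of radius comparable to $r$. By the weak Harnack inequality, $h\ge c(\eps')|x|^{-\beta}$ where $\rho\ge\eps'|x|$. For small $\eps'$, \eqref{LN} shows that the equation is nondegenerate on $\{\eps'|x|/2\le\rho\le4\eps'|x|\}$. Hence $|\nabla^jh|\le C|x|^{-\beta-j}$, $j\le2$, on $\{\eps'|x|\le\rho\le2\eps'|x|\}$. We glue $h$ to $|x|^{-\beta}$ across this set with a smooth cut-off function $\chi$ such that $|\nabla^j\chi|\le C|x|^{-j}$. Since $p>2$, the resulting potential satisfies \eqref{fuchs}.
\end{proof}

The second lemma is needed only for the examples with $p>4$. Let $E=[0,\infty)\subset\C$ and $\Delta(z)=\min\{1,\dist(z,E)\}$.

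\begin{lemma}\label{snow}
For $0<b<1/2$ there is a quasiconformal homeomorphism $\Phi$ of $\C$ such that $\Phi-\mathrm{id}$ is bounded and vanishes where $\Delta=1$, $\Phi$ is a smooth diffeomorphism off $E$, and
\begin{equation}\label{Phi}
|\nabla\Phi(z)e|\asymp\Delta(z)^{-b}|e|\quad\forall e\in\R^2,\qquad|\nabla^2\Phi(z)|\le C\Delta(z)^{-b-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf k:[0,1]\to\C$ be the von Koch arc from $0$ to $1$ built from four similarities of ratio $4^{b-1}\in(\frac14,\frac12)$. It satisfies $|\mathsf k(s)-\mathsf k(s')|\asymp|s-s'|^{1-b}$, and it lies in an isosceles triangle with base $[0,1]$. Put $\gamma(n+s)=n+\mathsf k(s)$ for integers $n\ge0$, $\gamma(x)=-|x|^{1-b}$ on $[-1,0]$, and $\gamma(x)=x$ for $x\le-1$. Then $\gamma-\mathrm{id}$ is bounded and
\begin{equation}\label{gam}
|\gamma(x)-\gamma(x')|\asymp|x-x'|\min\{1,|x-x'|+\dist(x,E)\}^{-b}.
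\end{equation}
So $\gamma$ is a quasisymmetric embedding of $\R$. By Tukia's theorem \cite{Tu}, it extends to a sense-preserving quasiconformal map of $\C$.

Through Riemann maps of $\C\setminus E$ and $\C\setminus\gamma(E)$, this extension induces a quasiconformal self-map of the disc. Replace that self-map by the Douady--Earle extension of its boundary values. By \cite{DE}, this extension is a real-analytic quasiconformal diffeomorphism. It is conformally natural, and it depends continuously, with all its derivatives, on the boundary map. It lies at bounded hyperbolic distance from the map it replaces. We thus obtain a quasiconformal homeomorphism $\Phi$ of $\C$ which is equal to $\gamma$ on $E$.

By naturality and the compactness of normalized quasiconformal maps, the extension is bi-Lipschitz and has bounded second derivatives in the hyperbolic metric. Koebe's distortion theorem then gives
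$$|\nabla\Phi(z)e|\asymp\frac{\dist(\Phi(z),\gamma(E))}{\dist(z,E)}\,|e|,\qquad|\nabla^2\Phi(z)|\le C\frac{|\nabla\Phi(z)|}{\dist(z,E)} .$$
By the quasisymmetry of $\Phi$ and \eqref{gam}, $\dist(\Phi(z),\gamma(E))\asymp\dist(z,E)\Delta(z)^{-b}$. This proves \eqref{Phi}.

It remains to make $\Phi$ the identity far from $E$. Let $R_n=\dist(z_n,E)\to\infty$, and rescale by $1/R_n$ about the point of $E$ nearest to $z_n$. Every limit of the rescaled maps is quasiconformal and fixes pointwise the limit of $E$, which is a line or a half-line. By the continuity and naturality of the Douady--Earle extension, the limit is the identity. Hence $|\Phi(z)-z|=o(\dist(z,E))$ and $\nabla\Phi(z)\to I$ as $\dist(z,E)\to\infty$. For large $R$, interpolate between $\Phi$ and the identity on $\{R\le\dist(z,E)\le2R\}$. The result is a proper local homeomorphism of the plane, hence a homeomorphism. A dilation by $1/(2R)$ completes the proof.
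\end{proof}

\subsection{The potential}

We treat two cases together.
\begin{itemize}
\item {\it Case A:} $p>N$, $\beta=0$, and $b>\max\{1,1/(p-2)\}$.
\item {\it Case B:} $p>4$, $\beta>\max\{0,(N-p)/p\}$, and $1/(p-2)<b<1/2$.
\end{itemize}
In both cases
$$\nu:=b(p-2)>1,\qquad\gamma:=p\beta+p-N>0 .$$

Write $x=e^{-t}(\sigma\sin\theta,\cos\theta)$ with $\sigma\in S^{N-2}$. Choose $\ell$ small and $t_0$ large, so that $\{t>t_0-2\ell,\ \theta<11\ell\}$ lies in the cone of Lemma \ref{back}. With $\theta_1=3\ell$ and $\theta_2=8\ell$, define two channels
$$\cC_i=\{Z_1>-2,\ |Z_2|<2\},\qquad Z=\big((t-t_0)/\ell,\ (\theta-\theta_i)/\ell\big),\qquad i=1,2 .$$
We fix the exponents
\begin{equation}\label{expo}
q=\max\Big\{1,\frac2{\nu-1}\Big\},\quad L=(1+q)(1+b),\quad M=(q+1)\nu+2+(2N+2)L,
\end{equation}
and put $\kappa=\gamma\ell/M$. From now on constants may depend on all these parameters.

In each channel we use coordinates $(\xi,y)=\Psi(Z)$, where $\Psi$ is defined below. For integers $k\ge0$ let
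$$\tau_k=2^{-k}e^{\kappa\xi},\qquad s_k=|y|\tau_k-1,\qquad\mathcal T_k=\{\tau_k>2,\ |s_k|<1/4\}.$$
The sets $\mathcal T_k$ are disjoint, form a locally finite family, and lie in $\{\xi>0,\ |y|<5/8\}$. On each of the two halves $\pm y>0$ of $\mathcal T_k$, the pair $(\tau_k,s_k)$ is a chart. Its differential stretches all vectors by a factor comparable to $\tau_k$, and its second derivatives are $O(\tau_k)$. The $k$-th wall is $\{s_k=0,\ \tau_k\ge4\}$.

\medskip\noindent{\it Case A.} We take $\Psi=\mathrm{id}$. In the channels we put $U=\vartheta(\tau_k)\tau_k^{-b-1}h(s_k)$ on $\mathcal T_k$, and $U=0$ elsewhere. Here $\vartheta$ is smooth, equal to $0$ on $(0,3]$ and to $1$ on $[4,\infty)$. The function $h\in C^2_c(-\frac14,\frac14)$ equals $|s|^{b+1}$ for $|s|\le\frac18$. The derivatives of $U$ in $Z$ of order at most $2$ are bounded, since $b>1$.

\medskip\noindent{\it Case B.} On each half of each $\mathcal T_k$, let $\Phi_1$ be given in the chart $\tau_k+is_k$ by the conjugate of $\Phi$ under $z\mapsto4+z/8$. Let $\Phi_1$ be the identity elsewhere. We put
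$$\Psi=(\Phi\circ\Phi_1)^{-1},\qquad U=\beta(t_0+\ell\xi).$$
The map $\Psi$ is quasiconformal, $\Psi-\mathrm{id}$ is bounded, and $\Psi$ is the identity near the boundary of the channel.

Let $\Delta_*$ be the minimum of $1$ and the distance from $(\xi,y)$ to the union of $E$ and of all the walls. On $\mathcal T_k$, the map $\Phi_1$ stretches by a factor comparable to $(\tau_k\Delta_*)^{-b}$, and then $\Phi$ stretches by a factor comparable to $\tau_k^b$. Outside the $\mathcal T_k$ we have $\Delta_*\asymp\Delta$. By \eqref{Phi} and the chain rule, $\Phi\circ\Phi_1$ therefore satisfies \eqref{Phi} with $\Delta_*$ in place of $\Delta$. For its inverse this means
$$|\nabla\Psi\,e|\asymp\Delta_*^b|e|,\qquad|\nabla^2\Psi|\le C\Delta_*^{2b-1}.$$
The set $\{\Delta_*=0\}$ has measure zero and $\Psi\in W^{1,2}_{loc}$. So $\Psi$ is $C^1$, with vanishing differential on this set. The field $|\nabla_ZU|^{p-2}\nabla_ZU$ is continuous and vanishes on $\{\Delta_*=0\}$. Elsewhere its derivative is bounded by $C\Delta_*^{bp-1}\le C$. Hence this field is Lipschitz.

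\medskip
In both cases we set $u=e^U$ in the two channels and $u=u_0$ elsewhere. In the channels,
$$d:=-\dive(|\nabla U|^{p-2}\nabla U)-(p-1)|\nabla U|^p=O(|x|^{-p}).$$
With $d=d_0$ elsewhere, $d$ satisfies \eqref{fuchs} and $u\in\cS(d)$.

We record the properties of this construction on the sets $R_k=\{\tau_k>16,\ 0<s_k<1/8\}$. We drop the index $k$ from $\tau$ and $s$. The map $(t,\theta)\mapsto(\tau,s)$ is uniformly quasiconformal on each half of $R_k$. Its differential is $O(\tau)$, and that of its inverse is $O((\tau/s)^b)$. Furthermore
\begin{equation}\label{Rk}
|x||\nabla U|\asymp(s/\tau)^b,\qquad u^p|x|^{N-p}\asymp e^{\gamma t}\asymp2^{kM}\tau^M .
\end{equation}
The planar Dirichlet integral is quasi-invariant under quasiconformal maps. Consequently, for any Lipschitz function $f$,
\begin{equation}\label{dir}
u^p|\nabla U|^{p-2}|\nabla_{t,\theta}f|^2|x|^{-2}\,dx\asymp2^{kM}\tau^{M-\nu}s^\nu|\nabla_{\tau,s}f|^2\,d\tau\,ds\,d\sigma\quad\text{on }R_k .
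\end{equation}

\subsection{The second solution}

\begin{theorem}\label{counter}
In Cases A and B, for every small $\delta>0$ there is $v\in\cS(d)$ such that $u\le v\le e^\delta u$ and
$$\liminf_{x\to0}\frac{v(x)}{u(x)}=1,\qquad\limsup_{x\to0}\frac{v(x)}{u(x)}=e^\delta .$$
\end{theorem}

\begin{proof}
{\it Step 1: approximate solutions.} Let $g_0(\theta)$ be smooth with values in $[0,1]$, equal to $0$ near $[0,5\ell]$ and to $1$ near $[6\ell,\pi]$. For small $r$ and $0\le\delta\le1$, let $v$ solve \eqref{main} in $\Omega\setminus\overline B_r$, with boundary values $ue^{\delta g_0}$ and with $u\le v\le e^\delta u$. It exists by the method of sub- and supersolutions.

The function $w=\log(v/u)$ is bounded. So the test functions of Lemma \ref{picone} are admissible as soon as they vanish on $\partial B_r$. In particular the comparison principle holds, and $w$ depends continuously on $\delta$ in the uniform norm. By the boundary $C^{1,\alpha}$ estimate \cite{Li}, $|x||\nabla w|\le C$ in the channels, uniformly in $r$ and $\delta$.

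We estimate $w$ in $\cC_1$, extending it by $0$ to $\cC_1\cap B_r$. The same argument, with $u$ and $v$ exchanged in \eqref{pic}, applies to $\delta-w$ in $\cC_2$. From now on $R_k$ refers to $\cC_1$, and outside $\cC_1$ we put $\xi=(t-t_0)/\ell$. Let $A\geq 2$ be a large number, to be chosen, and set
$$T_k=\{\tau>16,\ \tau^{-q}/A\le s\le\tau^{-q}\}\subset R_k,\qquad H=\sup_k\sup_{T_k}\tau^Lw .$$
For fixed $r$, the $\tau_k$ are bounded on the support of $w$, uniformly in $k$. So $H$ is a continuous function of $\delta$, and it vanishes at $\delta=0$. We shall find $\eps_0>0$ and $C$, independent of $r$ and $\delta$, such that
\begin{equation}\label{boot}
H\le\eps_0\quad\Longrightarrow\quad H\le C\delta^{2/(N+2)} .
\end{equation}

\medskip\noindent{\it Step 2: two Hardy inequalities.} With respect to $d\tau\,ds\,d\sigma$, define
$$I_k=\int_{R_k}\tau^{M-\nu}s^\nu|\nabla_{\tau,s}w|^2,\qquad J_k=\int_{T_k}\tau^{M-\nu}s^{\nu-2}w^2 .$$
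These integrals are finite, and they vanish for large $k$. Since $w=0$ for large $\tau$ and $M-\nu>1$, Hardy's inequality in the variable $\tau$ gives
\begin{equation}\label{hardy}
\int_{R_k}\tau^{M-\nu-2}s^\nu w^2\le CI_k .
\end{equation}
Since $\nu>1$, Hardy's inequality in the variable $s$, applied to $w$ minus its mean over $(\frac1{16},\frac18)$, gives
$$\int_0^{\tau^{-q}}s^{\nu-2}w^2\,ds\le C\int_0^{1/8}s^\nu w_s^2\,ds+C\tau^{-q(\nu-1)}\int_{1/16}^{1/8}w^2\,ds .$$
As $q(\nu-1)\ge2$, we conclude that
\begin{equation}\label{JI}
J_k\le CI_k,\qquad\text{with $C$ independent of }A .
\end{equation}

\medskip\noindent{\it Step 3: a weighted energy estimate.} We use a weight in the manner of Agmon \cite{Ag}. Let $\vartheta_1$ be smooth with values in $[0,1]$, equal to $0$ on $(0,8]$ and to $1$ on $[16,\infty)$. In $\cC_1$ put
$$\chi_k=\vartheta_1(\tau_k)\min\Big\{1,\Big(1+\frac{\log(s_k\tau_k^q)}{\log A}\Big)_+\Big\}\ \text{ if }s_k>0,\qquad\chi_k=0\ \text{ if }s_k\le0 .$$
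Outside $\cC_1$ put $\chi_k=\vartheta_1(\tau_k)$. These functions are locally Lipschitz away from $0$. Fix $j\ge0$ and let
$$\psi=2^{-(M+1)\sum_{k\ge j}\chi_k}.$$
On $R_k$ and on the support of $\nabla\chi_k$, we have $\chi_i=1$ for $i<k$ and $\chi_i=0$ for $i>k$. Hence, for $k\geq j$,
\begin{equation}\label{psi}
2^{kM}\psi\asymp2^{jM}2^{j-k}\quad\text{on these sets.}
\end{equation}
Outside $\cC_1$ we have $e^{\gamma t}\psi\le C2^{jM}$.

Take a cut-off function $\varphi$ with $|\nabla\varphi|\le C/r$, equal to $1$ in $\cC_1$ and for $|x|\ge2r$, and equal to $0$ on $\partial B_r\cap\{g_0>0\}$. Apply \eqref{pic} at the level $0$ with the test function $\Xi=\psi\varphi^p$. Since $a\asymp|\nabla U|^{p-2}+|\nabla w|^{p-2}$, Young's inequality gives
\begin{equation}\label{agmon}
\int u^p|\nabla U|^{p-2}|\nabla w|^2\,\Xi\le C\int u^p\Big(|\nabla U|^{p-2}w^2|\nabla\log\Xi|^2+w^p|\nabla\log\Xi|^p\Big)\Xi .
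\end{equation}
By \eqref{dir} and \eqref{psi}, the left-hand side is at least $c\,2^{jM}\sum_{k\ge j}2^{j-k}I_k$. The right-hand side has three kinds of contributions.

The term containing $\nabla\varphi$ is at most $C\delta^22^{jM}$, by \eqref{grad}, \eqref{mass} and $w\le\delta$.

In the band $8\le\tau_k\le16$ we have $|\nabla\chi_k|\le C_A/|x|$. For the same reasons, $\nabla\chi_k$ contributes there at most $C_A\delta^22^{jM}2^{j-k}$.

What remains comes from the sets $T_k$. There $|\nabla_{\tau,s}\chi_k|\le C/(s\log A)$. By \eqref{dir}, the first term of the integrand contributes at most $C(\log A)^{-2}2^{jM}2^{j-k}J_k$. By \eqref{Rk}, we also have on $T_k$
$$\frac{w|\nabla\log\psi|}{|\nabla U|}\le Cw\Big(\frac\tau s\Big)^{1+b}\le C_A\tau^Lw\le C_AH .$$
So if $H\le\eps_0:=1/C_A$, the second term of the integrand is bounded by the first.

Altogether,
$$\sum_{k\ge j}2^{j-k}I_k\le C_A\delta^2+\frac C{(\log A)^2}\sum_{k\ge j}2^{j-k}J_k ,$$
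with $C$ independent of $A$. We now fix $A$ so large that, by \eqref{JI}, the last sum is absorbed in the left-hand side. We obtain $I_j\le C\delta^2$ for every $j$.

\medskip\noindent{\it Step 4: conclusion.} Let $w_0$ be the value of $w$ at a point $(\tau,s,\sigma)$ of $T_j$. On $(\tau,\tau+1)\times(s,2s)\times S^{N-2}$, the function $w$ is Lipschitz with constant $C(\tau/s)^b\le C\tau^L$. Hence $w\ge w_0/2$ on a subset of this box of measure $c(w_0\tau^{-L})^N$. By \eqref{hardy} and Step 3,
$$\tau^{M-\nu-2-q\nu-NL}\,w_0^{N+2}\le C\delta^2 .$$
By \eqref{expo}, the exponent of $\tau$ equals $(N+2)L$. This proves \eqref{boot}.

Choose $\delta_1$ such that $C\delta_1^{2/(N+2)}<\eps_0$. By continuity in $\delta$, we have $H\le\eps_0$ for all $\delta\le\delta_1$ and all small $r$. Let $r\to0$. A subsequence of the approximate solutions converges in $C^1_{loc}(\Omega)$ to some $v\in\cS(d)$ with $u\le v\le e^\delta u$. It satisfies $\log(v/u)\le\eps_0\tau^{-L}$ on the set $T_0$ of $\cC_1$, and $\delta-\log(v/u)\le\eps_0\tau^{-L}$ on the set $T_0$ of $\cC_2$. Both sets accumulate at $0$ as $\tau\to\infty$.
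\end{proof}

Theorems \ref{unique} and \ref{counter} together prove the characterization \eqref{range}.

\medskip\noindent{\it Remark.} Lemma \ref{touch} does not use (H1)--(H3). Applied to the solutions of Theorem \ref{counter}, it produces two distinct ordered positive solutions of \eqref{main}, with a locally bounded potential, which touch at an interior point. So the strong comparison principle conjectured in \cite[Conjecture 3.1]{FP} is also false when $p>\min\{N,4\}$. This says nothing about the strong comparison principle for $d=0$.

\end{document}
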